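\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm, a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Van der Waerden's Conjecture over $\FF_q[t]$ in Every Characteristic}
\author{Claude}
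\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong form of van der Waerden's conjecture over $\FF_q[t]$, for every $q$ and every degree $n\geq3$: Of the $H^n$ monic polynomials of degree $n$ with coefficients in a box of side $H$, asymptotically $cH^{n-1}$ fail to have Galois group $S_n$. Only $O(H^{(n+1)/2+\eps})$ of these are irreducible. This exponent is optimal when $q$ is even and $n\equiv1\pmod 8$.
\end{abstract}

\maketitle

\section{Introduction}

Van der Waerden's conjecture \cite{vdW} concerns the Galois group $G_f$ of a polynomial
\begin{equation}\label{eq:f}
f=X^n+a_1X^{n-1}+\cdots+a_n,\qquad n\geq 3,
\end{equation}
with integer coefficients $|a_i|\leq H$. By Hilbert's irreducibility theorem, $G_f=S_n$ for almost all $f$. The conjecture says that there are $O(H^{n-1})$ exceptions. Its \emph{strong form} says that almost all the exceptions have a rational root, so that only $o(H^{n-1})$ of them are irreducible.

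Gallagher \cite{Gallagher} used the large sieve to bound the number of exceptions by $O(H^{n-1/2}\log H)$. After several improvements, among them \cite{Dietmann, CD}, Bhargava \cite{Bhargava} obtained $O(H^{n-1})$. For recent work on the strong form see \cite{Strong}. The hardest group to handle is $A_n$. Bary-Soroker, Ben-Porath and Matei \cite{BBM} conjecture that for $n\geq4$ it occurs for only
\begin{equation}\label{eq:BBM}
O(H^{n/2+\eps})
\end{equation}
polynomials, which is far beyond the known unconditional bounds.

Over $\FF_q[t]$, a saving of the same size as Gallagher's is given by the quantitative Hilbert irreducibility theorem of Bary-Soroker and Entin \cite{BE}. We know of no proof of either form of the conjecture that covers all $q$. Small characteristic is a real difficulty here. If the characteristic $p$ is at most $n$, then every prime may be wildly ramified. If $p=2$, then every discriminant is a square, so squarefullness of the discriminant, on which \cite{Bhargava} relies, carries no information.

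In this paper we prove the conjecture over $\FF_q[t]$, with a bound close to \eqref{eq:BBM}. Let $\cF_d$ be the set of polynomials \eqref{eq:f} with $a_i\in\FF_q[t]$ and $\deg a_i\leq d$. We put $H=q^{d+1}$, so that $\#\cF_d=H^n$. We call $f\in\cF_d$ \emph{exceptional} unless it is separable with Galois group $G_f=S_n$ over $\FF_q(t)$.

\begin{theorem}\label{thm:main}
Let $q$ be a prime power, let $n\geq3$ and let $\eps>0$. The number of irreducible exceptional $f\in\cF_d$ is
\[
O_{q,n,\eps}\big(H^{\frac{n+1}{2}+\eps}\big).
\]
\end{theorem}

\begin{remark}
If $q$ is even and $n\equiv1\pmod 8$, then $\gg H^{(n+1)/2}$ irreducible $f\in\cF_d$ have $G_f\leq A_n$. So the exponent cannot in general be lowered to the $n/2$ of \eqref{eq:BBM}. For every $q$ and every even $n$, the exponent is within $1/2$ of the truth. See Proposition~\ref{prop:lower} for both statements.
\end{remark}

The main case is that in which $G_f$ contains no transposition. We encode the ramification of such an $f$ in a system of equations over $\FF_q[t]$, and we bound the tangent spaces of this system by means of a vector bundle on $\PP^1$. Passing from tangent spaces to point counts by B\'ezout's theorem would lose a factor $C^d$, which is too much when $q$ is small. In Section~\ref{sec:systems} we show that for an arbitrary system the loss is only $q^{\eps d}$.

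The proof in Section~\ref{sec:systems} is a determinant method \cite{BP} with multiplicities \cite{DKSS}, in which Hasse derivatives serve as auxiliary variables. Such variables appear in the jet differentials of Green and Griffiths \cite{GG} and in the interpolation method of \cite{BCPZZ}. Bag, Baier, Chakraborty and Lynch \cite{BBCL} have used them to remove the B\'ezout loss in a particular problem on the large sieve. They too compare two expressions for one auxiliary function.

Together with a separate treatment of cubics, Theorem~\ref{thm:main} gives the strong form of the conjecture. The main term below counts the polynomials with a root in $\FF_q[t]$.

\begin{theorem}\label{thm:vdW}
Let $q$ be a prime power and let $n\geq4$. The number of exceptional $f\in\cF_d$ is
\[
\frac{q^{n-1}-1}{q^{n-2}-1}\,H^{n-1}+O_{q,n,\eps}\big(H^{n-2}+H^{\frac{n+1}{2}+\eps}\big).
\]
For $n=3$ the same formula holds with the error term $O_{q,\eps}(H^{17/9+\eps})$.
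\end{theorem}

\section{Set-up and preliminaries}\label{sec:setup}

We write $R=\FF_q[t]$ and $K=\FF_q(t)$. For a place $P$ of $K$ we denote by $K_P$ the completion, by $O_P$ its ring of integers and by $\varpi$ a uniformizer, with $\varpi=1/t$ at infinity. The symbol $|\cdot|$ is the absolute value at infinity with $|t|=q$. Implied constants may depend on $q$, $n$ and $\eps$. The dimension of a finite vector space is taken over $\FF_q$. We assume $d\geq1$.

The height $\hgt f$ of a monic $f\in R[X]$ is the largest degree of a coefficient. By Gauss's lemma, $\hgt f=\sum_\theta\log_q\max(1,|\theta|)$, where $\theta$ runs over the roots of $f$. In particular the height of a product is the sum of the heights.

Let $f$ be monic and separable of degree $n$ over a field $F$. Let $L=F[X]/(f)$ and let $\theta$ be the class of $X$. To first order, moving $\theta$ by $u\in L$ changes its characteristic polynomial by the polynomial $g$ of degree $<n$ with
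\begin{equation}\label{eq:ident}
g(\theta)=-uf'(\theta).
\end{equation}
\emph{We always identify $g$ with $u$.} If $f$ has coefficients in a discrete valuation ring $O$, then by Euler's lemma the polynomials $g\in O[X]$ correspond to the dual lattice $O[\theta]^\vee$ with respect to the trace form.

Now let $f\in\cF_d$ be separable and put $L_P=L\otimes_KK_P$. Let $B_P\subseteq L_P$ be the lattice of those $g$ with coefficients in $O_P$ if $P$ is finite, and in $t^dO_\infty$ if $P=\infty$. These lattices define a vector bundle $B\cong\cO(d)^n$ on $\PP^1$, whose global sections are the $g$ with coefficients of degree $\leq d$. The dual lattices define $B^\vee\cong\cO(-d)^n$. By Euler's lemma again, $B_\infty^\vee$ is spanned by the elements $t^{-d}\zeta_j$ for $0\leq j<n$, where
\begin{equation}\label{eq:zeta}
\zeta_j=\theta^j+a_1\theta^{j-1}+\cdots+a_j=-(a_{j+1}\theta^{-1}+\cdots+a_n\theta^{j-n}).
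\end{equation}
These elements are integral at infinity: use the first expression where $|\theta|\leq1$ and the second where $|\theta|>1$. Hence for every $P$ the maximal order of $L_P$ lies between $B_P^\vee$ and $B_P$.

We call the $O_P$-length $m_P$ of $B_P/B_P^\vee$ the \emph{multiplicity} of $P$. For finite $P$ it is the valuation of $\disc f$. Since $\deg\disc f\leq(2n-2)d$, we have
\begin{equation}\label{eq:mult}
\sum_Pm_P\deg P=2nd,\qquad m_\infty\geq2d.
\end{equation}
We write $\vol$ for $\log_q$ of the Haar measure on $L_P$, normalized so that $\vol\Lambda+\vol\Lambda^\vee=0$ for all $O_P$-lattices $\Lambda$. Thus $\vol B_P=\frac12m_P\deg P$.

The next lemma describes the ramification of a single branch. Let $O$ be a power series ring in $\varpi$ over a perfect field of characteristic $p$. Let $M$ be a separable extension of degree $\leq n$ of its fraction field, with valuation $\ord$, ramification index $e$ and different exponent $\delta$. Let $W$ be the ring of integers of the maximal unramified subextension, let $\pi$ be a uniformizer of $M$, and let $\phi\in W[X]$ be the Eisenstein polynomial of $\pi$. The map $\psi\mapsto\psi(\pi)$ identifies the polynomials of degree $<e$ over $W$ with $O_M$. For $0\leq s\leq\delta$ put
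\[
\cL(s)=\{\psi\in W[X]:\deg\psi<e,\ \ord\psi'(\pi)\geq s\}.
\]

\begin{lemma}\label{lem:branch}
\begin{enumerate}
\item $\cL(s)$ is defined by the vanishing of the coefficients of $\varpi^vX^j$ with $p\nmid j$ and $ev+j\leq s$. In particular it depends only on $W,e,s$.
\item We have $\phi-X^e\in\cL(\delta)$.
\item As a subset of $O_M$, $\cL(s)$ is a $W$-subalgebra that contains $\pi^{s+1}O_M$. Its colength over $W$ is $(1-1/p)s+O(1)$.
\item For a given element $\psi(\pi)$ of $O_M$, the number $\min(\delta,\ord\psi'(\pi))$ does not depend on $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The nonzero terms of $\psi'(\pi)$ have distinct valuations, which gives (1). We have $\ord\phi'(\pi)=\delta$, and either $p\mid e$ or $\delta=e-1$. This gives (2). It also gives the colength, which is $s-\lfloor s/p\rfloor$ if $p\mid e$ and is bounded, as is $s$, otherwise. The remaining assertions hold because $\psi(\pi)\mapsto\psi'(\pi)\,d\pi$ is the universal derivation into $\Omega_{O_M/W}\cong O_M/\pi^\delta$.
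\end{proof}

\section{Polynomial systems}\label{sec:systems}

A \emph{system of size $(N,d)$} consists of polynomials $F=(F_1,\ldots,F_N)$ in $R[Y_1,\ldots,Y_N]$, of total degree $\leq N$ in the $Y_\nu$ and of degree $\leq Nd$ in $t$, together with integers $d_\nu$ between $-Nd$ and $Nd$. (Systems with fewer equations or unknowns may be padded.) For $u\in K_\infty^N$ we put $\|u\|=\max_\nu|u_\nu|q^{-d_\nu}$. A \emph{solution} is a vector $y\in R^N$ with $F(y)=0$ and $\|y\|\leq1$. Its \emph{tangent space} is
\[
T_y=\{u\in R^N:J(y)u=0,\ \|u\|\leq1\},
\]
where $J$ is the Jacobian matrix of $F$. In this section implied constants may also depend on $N$ and on the parameter $\eta$ below. They do not depend on $d$ or on the system.

Fix $0<\eta\leq1$ and put $\lambda=\lceil\eta d\rceil$. We call a solution $y$ \emph{rigid} if there is no nonzero $u\in R^N$ with $J(y)u=0$ and $\|u\|\leq q^\lambda$. We first count the rigid solutions. Choose an integer $M=O(d)$ that exceeds the degree of $J(y)u$ whenever $y,u\in R^N$, $\|y\|\leq1$ and $\|u\|\leq q^\lambda$.

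\begin{lemma}\label{lem:frames}
For every rigid $y$ there are $N\times N$ matrices $\beta,\gamma$ over $R$, with entries of degree $O(d)$ and with $\det\gamma\neq0$, such that:
\begin{enumerate}
\item If $\|u\|\leq1$, then the coordinates of $\gamma^{-1}u$ have absolute value $\leq q^{-\lambda}$.
\item The matrix $\gamma^{-1}-t^{-M}\beta J(y)$ has entries in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma=\{u\in R^N:J(y)u\equiv0\bmod t^M\}$. By rigidity and the choice of $M$, every nonzero vector of $\Gamma$ has norm $>q^\lambda$. Let the columns $\gamma_i$ of $\gamma$ be a reduced basis of $\Gamma$ \cite{Mahler}, so that $\|\sum c_i\gamma_i\|=\max|c_i|\,\|\gamma_i\|$ for $c_i\in K_\infty$. Then (1) holds. Since $t^MR^N\subseteq\Gamma$, the entries of $\gamma$ have degree $O(d)$, and $t^M\gamma^{-1}$ has entries in $R$.

The map $t^M\gamma^{-1}\colon R^N\to(R/t^M)^N$ vanishes on $\Gamma$, so it factors through the image of $J(y)$ in $(R/t^M)^N$. The ring $R/t^M$ is self-injective, so the induced map extends to $(R/t^M)^N$. A lift $\beta$ of its matrix, with entries of degree $<M$, satisfies (2).
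\end{proof}

Define the Hasse derivatives of $y$ by $y(t+h)=\sum_jy^{(j)}h^j$. Substituting $t+h$ for $t$ in $F(y)=0$ gives
\begin{equation}\label{eq:chain}
J(y)y^{(j)}+\Phi_j(y,y^{(1)},\ldots,y^{(j-1)})=0,\qquad j\geq1.
\end{equation}
Here $\Phi_j$ is a vector of polynomials over $R$ that depends only on $F$. Each of its monomials has degree $\leq N$, and the orders of the derivatives in it add up to at most $j$.

Fix $k\geq1$. To a rigid solution $y$ we attach the point
\[
z(y)=(y,\beta,\gamma;\omega_1,\ldots,\omega_k)\in K^D,\qquad\omega_j=\gamma^{-1}y^{(j)}.
\]
We use the same letters for the coordinate functions on $\Aff^D$, and we also list them, in this order, as $Z_1,\ldots,Z_D$. The first $N_0=N+2N^2$ of them are the \emph{base coordinates}, and the entries of $\omega_j$ are the \emph{jet coordinates of order $j$}. We give $Z_i$ the weight $w_i=1$ if it is a base coordinate, and $w_i=(N+2)(2j-1)$ if it is a jet coordinate of order $j$.

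Let $\sigma$ be the automorphism of $K[Z]$ that fixes the base coordinates and satisfies
\[
\sigma(\omega_j)=\omega_j+t^{-M}\beta\,\Phi_j(y,\gamma\omega_1,\ldots,\gamma\omega_{j-1}).
\]
Consider a monomial of $\sigma(\omega_j)-\omega_j$. It has at most $N+1$ base factors. Its jet factors have total weight at most $(N+2)(2j-2)$, because either there are at least two of them or their total order is less than $j$. Hence
\begin{equation}\label{eq:triangular}
\sigma(Z_i)-Z_i\text{ involves only }Z_1,\ldots,Z_{i-1}\text{ and has weight }<w_i.
\end{equation}
The two coordinate systems have complementary virtues. By Lemma~\ref{lem:frames}(1), the jet coordinates of $z(y)$ have absolute value $\leq q^{-\lambda}$. By \eqref{eq:chain} and Lemma~\ref{lem:frames}(2), every $\sigma(Z_i)$ takes a value in $R$ at $z(y)$.

Let $V\subseteq\Aff^D$ be an irreducible variety over $\overline K$. We call $Z_i$ \emph{free} on $V$ if, as a function on $V$, it is transcendental over $\overline K(Z_1,\ldots,Z_{i-1})$. For a multi-index $c$ we write $|c|=\sum c_i$, and we denote by $G^{[c]}$ the corresponding Hasse derivative of $G\in K[Z]$.

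\begin{lemma}\label{lem:zero}
Let $G\neq0$ have leading monomial $Z^a$ in the lexicographic order with $Z_D>\cdots>Z_1$. Then there is $c$ with $|c|\leq\sum_{Z_i\text{ not free}}a_i$ such that $G^{[c]}$ does not vanish on $V$.
\end{lemma}

\begin{proof}
We use induction on $D$. Apply the lemma to the coefficient of $Z_D^{a_D}$ in $G$ and to the closure $V'$ of the projection of $V$ to $\Aff^{D-1}$, and let $c'$ be the resulting multi-index. Then $G^{[c',0]}$ has degree exactly $a_D$ in $Z_D$ over $\overline K(V')$. Take $c=(c',0)$ if $Z_D$ is free, and $c=(c',a_D)$ otherwise.
\end{proof}

\begin{lemma}\label{lem:cut}
There are constants $C_0=C_0(N,\eta)$ and $w=w(N,k)$ with the following property. If
\begin{equation}\label{eq:large}
\sum_{\text{free jet coordinates }Z_i}\frac1{w_i}>C_0,
\end{equation}
then some polynomial of degree $\leq w$ vanishes at all the points $z(y)$ in $V$, but not on $V$.
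\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of exponents of the monomials of weight $\leq w$, and let $U\subseteq K[Z]$ be their span. Put $S_i=\sum_{a\in\mathcal A}a_i$. As $w\to\infty$ we have $w_iS_i\sim w\,\#\mathcal A/(D+1)$. Choose $w$ so that any two of the numbers $w_iS_i$ have ratio at most $2$. Assume that there is no polynomial as in the lemma. We show that \eqref{eq:large} fails.

Write $c\prec c'$ if $|c|<|c'|$, or if $|c|=|c'|$ and $c_i<c_i'$ at the first index where they differ. At any point, a polynomial has a Taylor expansion in the coordinates $Z$ and another in the coordinates $\sigma(Z)$. By \eqref{eq:triangular}, their $\prec$-first nonzero terms have the same exponent and the same coefficient.

For $0\neq G\in U$ let $\nu(G)$ be the $\prec$-first $c$ such that $G^{[c]}$ is nonzero at some $z(y)\in V$. For each $c$, choose points $z(y)\in V$ such that the functionals $G\mapsto G^{[c]}(z(y))$ form a basis of the dual of $\{\nu\succeq c\}/\{\nu\succ c\}$. This gives $\#\mathcal A$ pairs $(y,c)$ in total. The determinant
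\[
\Delta=\det\Big(\binom ac z(y)^{a-c}\Big)_{(y,c),\,a\in\mathcal A}
\]
is nonzero, because the functionals have a block triangular matrix with invertible diagonal blocks in a basis of $U$ adapted to $\nu$.

If we use Taylor coefficients in the coordinates $\sigma(Z)$ instead, this matrix remains block triangular with the same diagonal blocks. Moreover, by \eqref{eq:triangular}, the bases $(Z^a)$ and $(\sigma(Z)^a)$ of $U$ differ by a unipotent matrix. So $\Delta$ does not change when we replace $z(y)$ by the value of $\sigma(Z)$ at $z(y)$. Therefore $\Delta\in R$, and $|\Delta|\geq1$.

By our assumption, $|\nu(G)|$ is the least order of a derivative of $G$ that does not vanish on $V$. For each $r$, the number of chosen pairs with $|c|\geq r$ is the dimension of $\{G\in U:|\nu(G)|\geq r\}$, hence the number of leading monomials of elements of this space. By Lemma~\ref{lem:zero}, each of these monomials has degree $\geq r$ in the non-free coordinates. Summing over $r$ gives
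\[
\sum_{(y,c)}|c|\leq\sum_{Z_i\text{ not free}}S_i.
\]
The base coordinates of $z(y)$ have degree $\leq Cd$ with $C=C(N)$. Expanding the determinant, we get
\[
0\leq\log_q|\Delta|\leq Cd\sum_{\text{base}}S_i-\lambda\Big(\sum_{\text{jet}}S_i-\sum_{(y,c)}|c|\Big)\leq(Cd+\lambda)\sum_{\text{base}}S_i-\lambda\sum_{\text{free jet}}S_i.
\]
So the sum in \eqref{eq:large} is at most $C_0=2N_0(C/\eta+1)$.
\end{proof}

It is essential that $C_0$ does not depend on $k$.

\begin{proposition}\label{prop:rigid}
A system of size $(N,d)$ has $O(q^{\eps d})$ rigid solutions.
\end{proposition}

\begin{proof}
Choose $e_0$ with $\eps p^{e_0}\geq N_0$, choose $e_1>e_0+4(N+2)C_0/\eps$, and take $k=p^{e_1}$. Starting from $V=\Aff^D$, apply Lemma~\ref{lem:cut} and B\'ezout's theorem repeatedly. This covers the points $z(y)$ by $O(1)$ irreducible varieties of degree $O(1)$ for which \eqref{eq:large} fails.

Let $V$ be one of them, and let $r(Q)$ be the number of its free jet coordinates of order $<Q$. Since $\sum_{p^e>j}p^{-e}\leq2/j$, we have
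\[
\sum_{e=e_0}^{e_1}\frac{r(p^e)}{p^e}\leq4(N+2)C_0.
\]
Hence $r(Q)\leq\eps Q$ for some $Q=p^e$ in this range. As $y^{(j)}=\gamma\omega_j$, the tuples $(y^{(j)})_{0\leq j<Q}$ with $z(y)\in V$ lie on a variety of degree $O(1)$ and dimension at most $N_0+r(Q)\leq2\eps Q$.

Write $y=\sum_{0\leq i<Q}t^ix_i$ with $x_i\in\FF_q[t^Q]^N$. Then $y^{(j)}=\sum_i\binom ijt^{i-j}x_i$ for $j<Q$. This is an invertible linear change of variables, so the tuples $(x_i)$ also lie on such a variety. Each of their coordinates lies in a set of size at most $q^{Nd/Q+1}$. A variety of dimension $r$ and bounded degree has $O(S^r)$ points in a grid of side $S$. So the number of tuples is $O(q^{2N\eps d})$, and $\eps$ is arbitrary.
\end{proof}

\begin{theorem}\label{thm:count}
For every system of size $(N,d)$ we have
\[
\sum_{y\text{ a solution}}q^{-\dim T_y}=O_{q,N,\eps}(q^{\eps d}).
\]
\end{theorem}

\begin{proof}
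Let $\dim T_y=\rho$. Raising every $d_\nu$ by $\lambda$ enlarges the tangent space to dimension at most $\rho+N\lambda$. As long as the space is nonzero, some vector in it attains one of the degree bounds, since we may multiply by $t$. Lowering that bound by $1$ lowers the dimension by $1$. We continue until the space is zero, and we write the final bounds as $d'_\nu+\lambda$. Then $d_\nu'\leq d_\nu$ and $\sum(d_\nu-d_\nu')\leq\rho+N\lambda$.

Write $y=c+y'$, where $y'_\nu$ consists of the terms of $y_\nu$ of degree $\leq d'_\nu$. Then $y'$ is a rigid solution of the system $F(c+Y)=0$ with bounds $d_\nu'$, which has size $(O(1),d)$. There are $O(d^Nq^{\rho+N\lambda})$ choices for $(d'_\nu)$ and $c$. We apply Proposition~\ref{prop:rigid}, sum over the $O(d)$ values of $\rho$, and take $\eta$ small.
\end{proof}

\section{Places of small multiplicity}\label{sec:small}

In this section we fix $m_0\geq1$ and a power $Q>2m_0$ of $p$, and we let $1\leq m\leq m_0$. We work over $\Bbbk=\overline{\FF}_q$ and put $O=\Bbbk[[\tau]]$. Consider the monic $f\in O[X]$ of degree $n$ whose discriminant has valuation $m$ and whose Galois group over $\Bbbk((\tau))$ contains no transposition. Let $\Sigma_m\subseteq(O/\tau^Q)^n=\Aff^{nQ}(\Bbbk)$ be the set of their reductions.

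The following dimension count is modeled on the proof of Serre's mass formula \cite{Serre}.

\begin{lemma}\label{lem:dimension}
The Zariski closure of $\Sigma_m$ has dimension at most $nQ-\frac m2-1$.
\end{lemma}

\begin{proof}
We use Hensel's lemma in the following form. Let $\Phi\colon O^\nu\to O^\nu$ be a polynomial map whose Jacobian determinant at $x$ has valuation $j<Q/2$. The classes $x+z\bmod\tau^Q$ with $d\Phi(x)z\equiv0\bmod\tau^Q$ form an affine space of dimension $j$. On this space $\Phi$ is constant modulo $\tau^Q$, and the space contains the reduction of a preimage of each lift of that constant. By \eqref{eq:ident}, the characteristic polynomial map on the maximal order of an \'etale algebra has $j=(m+\delta)/2$. Here $\delta$ and $m$ are the valuations of the discriminants of the algebra and of the element.

Consider one extension of $\Bbbk((\tau))$, of degree $e$ and different exponent $\delta\leq m$. Its uniformizers modulo $\tau^Q$ form a variety of dimension $eQ-1$, on which the characteristic polynomial map has fibres of dimension $\delta$. So the reductions of the Eisenstein polynomials \emph{of this extension} form a set of dimension $eQ-1-\delta$. By Lemma~\ref{lem:branch}(1),(2), the reductions of \emph{all} Eisenstein polynomials with invariants $(e,\delta)$ form a set of dimension at most $eQ-1-\delta+\mu$, where
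\[
\mu=0\ \text{ if }p\nmid e,\qquad\mu=\lfloor\delta/p\rfloor-e/p+1\ \text{ if }p\mid e.
\]

Every $f$ under consideration is the characteristic polynomial of an element $(\psi_i(X))_i$ of $\prod_iO[X]/(\phi_i)$, where $\phi_i$ is Eisenstein of degree $e_i$ and $\deg\psi_i<e_i$. Fix the invariants $(e_i,\delta_i)$. Let $\mathcal X$ be the constructible set of tuples $(\phi_i,\psi_i)$ modulo $\tau^Q$ for which $\disc f$ has valuation $m$. Then
\begin{equation}\label{eq:dimX}
\dim\mathcal X\leq nQ+\sum_i(e_iQ-1-\delta_i+\mu_i).
\end{equation}
Within a fibre of $\mathcal X\to\Aff^{nQ}$ we may first change the uniformizers, and then move the $\psi_i$ by Hensel's lemma. So every nonempty fibre has dimension at least $\sum(e_iQ-1-\delta_i)+(m+\sum\delta_i)/2$. The image therefore has dimension at most
\[
nQ-\frac m2-\sum_i\sigma_i,\qquad\sigma_i=\frac{\delta_i}2-\mu_i.
\]
For a tame branch, $\sigma_i=(e_i-1)/2$. For a wild branch, $\sigma_i=\delta_i/2-\lfloor\delta_i/p\rfloor+e_i/p-1$ with $\delta_i\geq e_i\geq p$. In particular $\sigma_i\geq0$. It remains to gain one more dimension, and there are three cases.

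Suppose that all $e_i=1$. Since $m\geq1$, two of the $\psi_i$ agree modulo $\tau$. This improves \eqref{eq:dimX} by $1$.

Suppose that some $e_i>1$ and $p$ is odd. A ramified branch has $\sigma_i\geq1$ unless $e_i=2$ or $e_i=\delta_i=p=3$, and in these cases $\sigma_i=1/2$. So $\sum\sigma_i<1$ forces a single ramified branch, of one of these two kinds. Its Galois group is $S_2$ or, as its discriminant has odd valuation, $S_3$. Both contain a transposition, so this does not occur.

Suppose that some $e_i>1$ and $p=2$. A branch with $e_i\geq3$ has $\sigma_i\geq1$, so we may assume that all ramified branches are quadratic, and that the first is one of them. As there is no transposition, its Artin--Schreier class is a sum of classes of other branches. The class of $X^2+\alpha X+\beta$ is that of $\beta/\alpha^2$, and it depends only on the polar part. So this is a constructible condition on $\mathcal X$. It depends only on the extensions, so imposing it does not affect our bound on the fibres. It leaves finitely many choices for the first extension once the other $\phi_i$ are given. This improves \eqref{eq:dimX} by $\mu_1\geq1$.
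\end{proof}

We now let the place move. Consider the pairs $(s,f)$ with $s\in\Bbbk$ and with $f$ a monic polynomial of degree $n$ over $\Bbbk[t]/(t^Q-s)$. Expanding the coefficients of $f$ in the basis $1,t,\ldots,t^{Q-1}$, we identify these pairs with the points of $\Aff^{1+nQ}$. Let $\mathcal Y_m$ be the set of pairs such that $f\in\Sigma_m$ for $\tau=t-s^{1/Q}$. Let $Y_{m,0}$ be its Zariski closure, and let $Y_{m,l+1}$ be the singular locus of $Y_{m,l}$, all with their reduced structures. These varieties are defined over $\FF_q$, and each point of $\mathcal Y_m$ is a nonsingular point of exactly one of them.

\begin{proposition}\label{prop:small}
Let $(s,f)\in\mathcal Y_m$ be a nonsingular point of $Y=Y_{m,l}$. The tangent space of $Y$ at this point
\begin{enumerate}
\item has dimension at most $nQ-m/2$,
\item lies in the hyperplane $ds=0$,
\item contains the vector $(0,hf'\bmod f)$ for every $h\in\Bbbk[t,X]$.
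\end{enumerate}
\end{proposition}

\begin{proof}
The set $\mathcal Y_m$ is the image of $\Aff^1\times\Sigma_m$ under a morphism, so (1) follows from Lemma~\ref{lem:dimension}.

Let $Y'$ be the component of $Y$ through our point. In the ring $\Bbbk(Y')[t]/(t^Q-s)$, the discriminant of the universal polynomial is nonzero, because $m<Q$. It is not a unit, because its norm vanishes on $\mathcal Y_m$. So this ring is not a field, and $s$ is a $p$-th power in $\Bbbk(Y')$. This proves (2).

For $c\in\Bbbk$ let $f_c$ be the characteristic polynomial of $\theta+ch(t,\theta)$. Consider the morphism $\Theta(s,f,c)=(s,f_c,c)$ of $\Aff^{1+nQ}\times\Aff^1$. For all but finitely many $c$, the element $\theta+ch(t,\theta)$ generates $O[\theta]$. Hence $\Theta$ maps $Y_{m,0}\times\Aff^1$ into itself.

Suppose that $\Theta$ maps $Y_{m,i}\times\Aff^1$ into itself, and let $x\in Y_{m,i+1}$. The map $\Theta$ fixes $(x,0)$ and is \'etale there, so it induces an automorphism of the completed local ring of the ambient space. This automorphism maps the ideal of $Y_{m,i}\times\Aff^1$ into itself, hence onto itself. So the restriction of $\Theta$ to $Y_{m,i}\times\Aff^1$ is \'etale near $(x,0)$, and it takes singular points to singular points there. It follows that $\Theta(x,c)\in Y_{m,i+1}\times\Aff^1$ for almost all $c$, and so for all $c$.

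By induction $\Theta$ preserves $Y\times\Aff^1$. Differentiating at $c=0$ and using \eqref{eq:ident} gives (3).
\end{proof}

\section{Places of large multiplicity}\label{sec:large}

The varieties of the last section have unbounded complexity as $m\to\infty$. For large $m$ we use an explicit parametrization instead. It loses a bounded power of $q^{\deg P}$ at each place, and it needs no assumption on the Galois group. Implied constants in this section depend only on $n$.

Let $f\in\cF_d$ be separable and let $P$ be a place with $m=m_P\geq1$. Write $L_P=\prod_iL_i$ and $\theta=(\theta_i)$, and let $W_i,e_i,\delta_i,\cL_i$ be as in Lemma~\ref{lem:branch}. For finite $P$ put $D_i=0$ and $t_P=1$. For $P=\infty$ put $D_i=\lceil\log_q\max(1,|\theta_i|)\rceil$ and $t_P=t^{-d-n}$. Then $t^{-D_i}\theta_i$ is integral, and
\begin{equation}\label{eq:D}
\sum_i[L_i:K_P]D_i\leq d+n.
\end{equation}
Given uniformizers $\pi=(\pi_i)$ with Eisenstein polynomials $\phi_i$, write $t^{-D_i}\theta_i=\psi_i(\pi_i)$ and put $\alpha_i=\min(\delta_i,\ord\psi_i'(\pi_i))$. We call the list $(W_i,e_i,\delta_i,\alpha_i,D_i)_i$ the \emph{type} of $f$ at $P$. It does not depend on $\pi$. Since $\delta_i,\alpha_i,D_i\leq m$, there are $O(m^{3n})$ types.

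The type determines the free $O_P$-module
\[
\cT=\bigoplus_i\cL_i(\delta_i)\times\cL_i(\alpha_i)\cong O_P^{2n}.
\]
For $y=(\varphi_i,\chi_i)_i\in\cT$, take the characteristic polynomial over $K_P$ of $(t^{D_i}\chi_i(X))_i$ acting on $\prod_iW_i[X]/(X^{e_i}+\varphi_i)\otimes K_P$. Let $\Psi_P(y)$ be $t_P$ times the vector of its non-leading coefficients. By \eqref{eq:D}, $\Psi_P\colon O_P^{2n}\to O_P^n$ is given by polynomials over $O_P$ of bounded degree. It depends only on the type and on $d$. By Lemma~\ref{lem:branch}, each choice of $\pi$ gives a point
\[
y(\pi)=(\phi_i-X^{e_i},\psi_i)_i\in\cT\qquad\text{with}\qquad\Psi_P(y(\pi))=t_P\mathbf a,\quad\mathbf a=(a_1,\ldots,a_n).
\]

Identify polynomials with their values at $\pi_i$, and write $\phi_i',\psi_i'$ for $\phi_i'(\pi_i),\psi_i'(\pi_i)$. Changing $\phi_i$ by $w_i$ moves its root by $-w_i/\phi_i'$ to first order. So, under \eqref{eq:ident}, the differential of $t_P^{-1}\Psi_P$ at $y(\pi)$ is
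\begin{equation}\label{eq:diff}
(w_i,v_i)_i\longmapsto\big(t^{D_i}(v_i-w_i\psi_i'/\phi_i')\big)_i\in L_P.
\end{equation}
Let $\Lambda$ and $\Xi$ be the image and the kernel of this map on $\cT$. By Lemma~\ref{lem:branch}(3), $\Xi$ contains $\bigoplus_i\pi_iO_{L_i}\cdot(\phi_i',\psi_i')$. We denote the index by $q^\rho$.

\begin{lemma}\label{lem:volume}
We have $\rho=O(m\deg P)$, $\varpi^nB_P^\vee\subseteq\Lambda$, and
\[
\vol\Lambda+2\rho\leq d\cdot\mathbf 1_{P=\infty}+O(\deg P).
\]
\end{lemma}

\begin{proof}
We treat one branch at a time, drop the index $i$, and measure volumes and indices by lengths over $W$. At first we ignore the factor $t^D$. On $O_L\times O_L$ the map \eqref{eq:diff} has image $\pi^{\alpha-\delta}O_L$, of volume $\delta/2-\alpha$, and kernel $\pi^{-\alpha}O_L(\phi',\psi')$. The lattice $\cT$ has colength $(1-1/p)(\delta+\alpha)+O(1)$ in $O_L\times O_L$, and $\Xi$ has colength $\alpha+1-\rho$ in the full kernel. Hence
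\[
\vol\Lambda=\frac\delta2-\Big(1-\frac1p\Big)(\delta+\alpha)-\rho+O(1).
\]
Project $\Xi$ to the first coordinate if $\alpha=\delta$, and to the second otherwise. This shows that $\rho$ is at most the length of $\cL(\alpha)/\pi^{\alpha+1}O_L$, which is $\alpha/p+O(1)$. Therefore
\[
\vol\Lambda+2\rho\leq\Big(\frac1p-\frac12\Big)\delta+\Big(\frac2p-1\Big)\alpha+O(1)\leq O(1).
\]
We sum over the branches. By \eqref{eq:D}, the factors $t^{D_i}$ add at most $d+n$ when $P=\infty$.

For the inclusion, note that $\Lambda\supseteq\bigoplus_i\cL_i(\alpha_i)$. If $D_i=0$, then the ring $\cL_i(\alpha_i)$ contains $O_P[\theta_i]$, and hence the $i$-th component of $B_P^\vee$. Suppose that $D_i>0$. Then $x=\varpi/\psi_i(\pi_i)$ is integral. Differentiating $x\,\psi_i(\pi_i)=\varpi$ shows that $\varpi x\in\cL_i(\alpha_i)$. Hence $\varpi\theta_i^{-1}=\varpi^{D_i}x\in\cL_i(\alpha_i)$. By \eqref{eq:zeta}, $\cL_i(\alpha_i)$ then contains the $i$-th component of $\varpi^nt^{-d}\zeta_j$ for every $j$.
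\end{proof}

\begin{proposition}\label{prop:large}
Put $k_P=2(m+2n+1)$. There are integers $\kappa_P,\rho_P\geq0$ and a set $S_P$ of solutions of
\[
\Psi_P(y)\equiv t_P\mathbf a\pmod{\varpi^{k_P}},\qquad y\in(O_P/\varpi^{k_P})^{2n},
\]
with $\#S_P\gg m^{-2}q^{\kappa_P-\rho_P}$, such that for every $y\in S_P$:
\begin{enumerate}
\item The kernel of $d\Psi_P(y)$ on $(O_P/\varpi^{k_P})^{2n}$ has dimension $\kappa_P$.
\item There is a lattice $B_P^\vee\subseteq E_P\subseteq B_P$ with $\vol E_P+2\rho_P\leq d\cdot\mathbf1_{P=\infty}+O(\deg P)$. It contains every $g\in B_P$ for which $t_Pg$ lies in the image of $d\Psi_P(y)$ modulo $\varpi^{k_P}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $k=k_P$. Let $I\subseteq O_P^n$ be the image of $d\Psi_P(y(\pi))$, and let $q^j$ be its index. By Lemma~\ref{lem:volume} we have $\varpi^{m+2n}O_P^n\subseteq I$, so $\varpi^{k/2}O_P^n\subseteq\varpi I$. The kernel $\Xi$ is a direct summand of $O_P^{2n}$ of rank $n$. So some coordinate projection $\pr\colon O_P^{2n}\to O_P^n$ maps it isomorphically onto $O_P^n$.

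Identify the product of the maximal ideals of the $O_{L_i}$ with $O_P^n$, and give it measure $1$. The tuples $\pi$ form a subset of measure $\geq2^{-n}$. There are $O(m^2)$ possibilities for $(\rho,j,\pr)$, so these data are constant on an open set $\Omega$ of tuples of measure $\gg m^{-2}$. The differential of $\pi\mapsto y(\pi)$ is $(\xi_i)\mapsto-(\xi_i\phi_i',\xi_i\psi_i')_i$. So on $\Omega$ the map $\pi\mapsto\pr y(\pi)$ locally multiplies the measure by $q^{-\rho}$. It is given by rational functions of bounded degree, so by B\'ezout's theorem its fibres in $\Omega$ have bounded size. Its image thus has measure $\gg m^{-2}q^{-\rho}$, and meets $\gg m^{-2}q^{nk\deg P-\rho}$ classes modulo $\varpi^k$.

For each of these classes choose one $\pi\in\Omega$. Let $S_P$ consist of the classes of $y(\pi)+z$, where $z\in\ker\pr$ and $d\Psi_P(y(\pi))z\in\varpi^kO_P^n$. The differential maps $\ker\pr$ isomorphically onto $I$. So there are $q^j$ such $z$ modulo $\varpi^k$, and all of them are divisible by $\varpi^{k/2}$. It follows that $y(\pi)+z$ solves the congruence, and by Nakayama's lemma the differential at this point still has image $I$. The proposition now holds with $\kappa_P=nk\deg P+j$, $\rho_P=\rho$ and $E_P=\varpi^{-n}\Lambda\cap B_P$.
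\end{proof}

\section{Polynomials without transpositions}

We now combine the last three sections.

\begin{theorem}\label{thm:notrans}
The number of separable $f\in\cF_d$ for which $G_f$ contains no transposition is $O(H^{(n+1)/2+\eps})$.
\end{theorem}

\begin{proof}
Let $C$ be large in terms of $n$. Choose $m_0\geq1/\eps$ such that $Cm^{3n+2}\leq q^{\eps m}$ for all $m>m_0$, and choose a power $Q>2m_0$ of $p$. We may assume that $d$ is large in terms of $Q$. Implied constants in exponents depend only on $n$.

Let $f$ be as in the theorem. We call a place $P$ \emph{large} if $m_P>m_0$, and \emph{small} if $1\leq m_P\leq m_0$. By \eqref{eq:mult}, the place $\infty$ is large, and
\begin{equation}\label{eq:few}
\sum_{P\text{ large}}\deg P\leq2n\eps d,\qquad\prod_{P\text{ large}}Cm_P^{3n+2}\leq q^{2n\eps d}.
\end{equation}

\emph{Step 1: the system.} Put $s=t^Q$, and write $\mathbf a=\sum_{0\leq i<Q}t^ix_i$ with $x=(x_i)\in\FF_q[s]^{nQ}$. For a small prime $P$, the polynomial $P^Q$ is irreducible in $\FF_q[s]$, of degree $\deg P$. Let $c$ be one of its roots. The inertia group at $P$ contains no transposition, so $(c,x(c))\in\mathcal Y_{m_P}$. Let $\Pi_{m,l}\in\FF_q[s]$ be the product of the $P^Q$ for which $m_P=m$ and this point is a nonsingular point of $Y_{m,l}$.

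We regard $\mathbf a$, with its degree bound $d$, as unknown. We also regard each $\Pi_{m,l}$ as an unknown monic polynomial of prescribed degree. For each $\Phi$ in a fixed set of generators over $\FF_q$ of the ideal of $Y_{m,l}$, we introduce an unknown $z_\Phi\in\FF_q[s]$ and the equation
\begin{equation}\label{eq:sys1}
\Phi(s,x)=\Pi_{m,l}\,z_\Phi.
\end{equation}

Next, let $\Pi=\prod P^{k_P}$, the product being over the finite large places. By the Chinese remainder theorem there is a polynomial map $\Psi$ over $R$, with coefficients of degree $<\deg\Pi$, that is congruent to each $\Psi_P$ modulo $P^{k_P}$. We also truncate the coefficients of $\Psi_\infty$ modulo $t^{-k_\infty}$. We add the equations
\begin{equation}\label{eq:sys2}
\mathbf a=\Psi(y)+\Pi z,\qquad t_\infty\mathbf a=\Psi_\infty(y_\infty)+t^{-k_\infty}z_\infty.
\end{equation}
Here $y\in R^{2n}$ has degree $<\deg\Pi$, and $y_\infty\in\FF_q[1/t]^{2n}$ has degree $<k_\infty$ in $1/t$. The unknowns $z_\Phi$, $z\in R^n$ and $z_\infty\in\FF_q[1/t]^n$ are given sufficiently large degree bounds of size $O(d)$.

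We clear the powers of $1/t$ and expand in the basis $(t^i)_{i<Q}$. This changes neither the solutions nor their tangent spaces, and it turns \eqref{eq:sys1} and \eqref{eq:sys2} into a system of size $(N,d)$ over $\FF_q[s]$, with $N$ independent of $d$ and $f$.

The system depends only on the degrees of the $\Pi_{m,l}$ and on the large places, with their multiplicities and types. By \eqref{eq:few} there are $O(q^{2n\eps d})$ choices for the set of large places. Given the multiplicities, there are at most $q^{2n\eps d}\prod m_P^{-2}$ choices for the types, and $\sum_{m>m_0}m^{-2}<1$. So only $q^{O(\eps d)}$ systems occur. Each element of $\prod_{P\text{ large}}S_P$ extends $f$ to a solution of its system.

\emph{Step 2: the tangent space.} Fix one of these solutions, and let $T$ be its tangent space. We mark the components of a tangent vector by dots, and we let $g$ be the polynomial with coefficients $\dot{\mathbf a}$. It is a global section of $B$.

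Let $c$ be a root of $\Pi_{m,l}$. It is a simple root, and we put $\dot c=-\dot\Pi_{m,l}(c)/\Pi_{m,l}'(c)$. Compare the linearization of \eqref{eq:sys1} with its derivative with respect to $s$, both at $s=c$. This shows that $(\dot c,\dot x(c)+\dot c\,x'(c))$ is tangent to $Y_{m,l}$. By Proposition~\ref{prop:small}(2), $\dot c=0$. As this holds for all roots and $\deg\dot\Pi_{m,l}<\deg\Pi_{m,l}$, we get $\dot\Pi_{m,l}=0$.

It also follows that $(0,\dot x(c))$ is tangent to $Y_{m,l}$. This is an $\FF_q(c)$-linear condition on $g$ modulo $P^Q$, where $P$ is the prime that corresponds to $c$. It defines an $\FF_q[s]$-submodule $E_P$ of $B_P$. By Proposition~\ref{prop:small}(1),(3), $E_P$ has codimension at least $\frac12m_P\deg P$ and contains $O_P[\theta]=B_P^\vee$. In particular $\vol E_P\leq0$.

For large $P$ we take $E_P$ from Proposition~\ref{prop:large}, and then $g\in E_P$ by \eqref{eq:sys2}. If $m_P=0$ we take $E_P=B_P$. The $E_P$ define a vector bundle $E$ of rank $nQ$ on the projective $s$-line, and $g\in H^0(E)$. By Proposition~\ref{prop:large}(1), the tangent vectors with $g=0$ form a space of dimension $\kappa=\sum_{P\text{ large}}\kappa_P$. Hence
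\begin{equation}\label{eq:tangent}
\dim T\leq h^0(E)+\kappa.
\end{equation}

\emph{Step 3: the bundle.} Write $E=\bigoplus_{i=1}^{nQ}\cO(\lambda_i)$. The bundle $E$ lies between the direct images of $B^\vee\cong\cO(-d)^n$ and $B\cong\cO(d)^n$. Their summands have degrees within $2$ of $-d/Q$ and $d/Q$, respectively. So $|\lambda_i+1|\leq d/Q+3$ for all $i$, and
\[
h^0(E)=\sum_i\max(\lambda_i+1,0)\leq\frac12\sum_i\Big(\lambda_i+1+\frac dQ+3\Big)=\frac{\chi(E)+nd+3nQ}2.
\]
Put $\rho=\sum_{P\text{ large}}\rho_P$. By \eqref{eq:mult}, \eqref{eq:few} and our bounds on the volumes,
\[
\chi(E)=\chi(B^\vee)+\sum_P(\vol E_P-\vol B_P^\vee)=n+\sum_P\vol E_P\leq d-2\rho+O(\eps d).
\]
Together with \eqref{eq:tangent}, this gives
\[
\dim T\leq\frac{n+1}2d+\kappa-\rho+O(\eps d).
\]

\emph{Step 4: the count.} By Proposition~\ref{prop:large} and \eqref{eq:few}, we have attached at least $q^{\kappa-\rho-O(\eps d)}$ solutions to $f$. So the sum of $q^{-\dim T}$ over them is at least $q^{-(n+1)d/2-O(\eps d)}$. By Theorem~\ref{thm:count}, the sum of $q^{-\dim T}$ over all the solutions of all our systems is $\ll q^{O(\eps d)}$. A solution determines $f$, and $\eps$ is arbitrary, so the theorem follows.
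\end{proof}

\section{Imprimitive polynomials}

It remains to treat the groups that do contain a transposition. We adapt the approach of Widmer \cite{Widmer}, as refined in \cite{BBM}.

Let $M/K$ be a separable extension of degree $a\leq n$, and let $\pi$ be the corresponding cover of $\PP^1$. Degrees of divisors, and the dimensions $\ell(D)$ of the Riemann--Roch spaces $L(D)$, are taken over $\FF_q$. We let $2\gamma$ be the degree of a canonical divisor of $M$, so that $\gamma\geq-a$. If $D$ is nonspecial, then $\ell(D)=\deg D-\gamma$. If $D$ is effective and special, then $\ell(D)\leq\frac12\deg D+a$ by Clifford's theorem.

The first lemma is a crude analogue of Schmidt's bound \cite{Schmidt}.

\begin{lemma}\label{lem:fields}
There are $O(q^{(a+1)\gamma})$ extensions $M$ with given $a$ and $\gamma$.
\end{lemma}

\begin{proof}
Let $j=\lfloor2\gamma/a\rfloor+2$. The divisor $(j-1)\pi^*\infty$ is nonspecial, so $\pi_*\cO(j\pi^*\infty)$ is generated by its global sections. Thus $L(j\pi^*\infty)$ spans $M$ over $K$. Some linear combination of its elements, with coefficients in $R$ of bounded degree, avoids all proper subextensions. The $i$-th coefficient of its minimal polynomial has degree at most $ij+O(1)$. This leaves $O(q^{ja(a+1)/2})$ possibilities.
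\end{proof}

\begin{proposition}\label{prop:imprimitive}
The number of separable irreducible $f\in\cF_d$ with $G_f$ imprimitive is $O(H^{(n+1)/2+\eps})$.
\end{proposition}

\begin{proof}
There is a field $K\subset M\subset K(\theta)$ with $[M:K]=a\geq2$ and $[K(\theta):M]=b\geq2$. The polynomial $f$ is the norm of the minimal polynomial $h$ of $\theta$ over $M$. Let $D$ be the least effective divisor such that the coefficients of $h$ lie in $L(D)$. It is supported over $\infty$, and $\deg D=\hgt f\leq d$ by Gauss's lemma. Given $M$, there are $O(d^a)$ choices for $D$.

Suppose first that $\ell(D)\leq d/2+a$. The $a$ conjugates of $h$ are distinct, so $h(c)$ generates $M$ for some $c\in R$ of bounded degree. The minimal polynomial of $h(c)$ has height at most $d+O(1)$, so there are $O(H^a)$ choices for the pair $(M,h(c))$. Then $h$ is determined by $b-1$ further elements of $L(D)$. This case contributes $O(d^aH^{a+(b-1)/2})$. Since $(a-1)(b-2)\geq0$, the exponent is at most $(n+1)/2$.

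Otherwise $D$ is nonspecial, so $\ell(D)\leq d-\gamma$ and $\gamma<d/2$. By Lemma~\ref{lem:fields} this case contributes
\[
\ll d^a\sum_{-a\leq\gamma<d/2}q^{(a+1)\gamma+b(d-\gamma)}\ll d^{a+1}\big(H^b+H^{(a+b+1)/2}\big).
\]
Again both exponents are at most $(n+1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An irreducible inseparable $f$ is a polynomial in $X^p$, and there are at most $H^{n/2}$ of these. By a theorem of Jordan, a primitive subgroup of $S_n$ that contains a transposition equals $S_n$. So Theorem~\ref{thm:notrans} and Proposition~\ref{prop:imprimitive} cover all the other cases.
\end{proof}

We end this section with the lower bounds.

\begin{proposition}\label{prop:lower}
\begin{enumerate}
\item If $n\geq4$ is even, then $\gg H^{n/2}$ irreducible $f\in\cF_d$ are exceptional.
\item Suppose that $q$ is even and $n\equiv1\pmod8$, or that $q$ is a power of $4$ and $n\equiv1\pmod4$. Then $\gg H^{(n+1)/2}$ irreducible separable $f\in\cF_d$ have $G_f\leq A_n$.
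\end{enumerate}
\end{proposition}

\begin{proof}
In (1) take $f=h(X^2+X)$ with $h$ monic of degree $n/2$. In (2) write $n=4r+1$, and take
\[
f=U(X^4)+XV(X^4),
\]
where $\deg U\leq r$ and $V$ is monic of degree $r$. The two families have $n/2$ and $(n+1)/2$ free coefficients. Their generic members are irreducible, being monic and linear in the constant term. By \cite[Theorem~1.1]{BE}, irreducibility is preserved by all but a proportion $O(dq^{-d/2})$ of the specializations of the free coefficients to monic polynomials of degree $d$. In (1) the field $K(\theta^2+\theta)$ has index $2$ in $K(\theta)$, so $f$ is exceptional.

In (2) an irreducible $f$ is separable, as $n$ is odd. Let $P\nmid\disc f$ be a prime. Lift $f\bmod P$ to a polynomial $\tilde f$ of the same shape over an unramified extension $W$ of $\mathbb Z_2$. Then $\tilde f'=\tilde V(X^4)+4h$, where $h=rX^{n-1}+\cdots$ has degree $<n$. Let $\xi$ run over the roots of $\tilde f$. We have $\disc\tilde f=\prod\tilde f'(\xi)$ and $\sum h(\xi)/\tilde f'(\xi)=r$, so
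\[
\operatorname{Res}(\tilde V,\tilde U)^4=\prod_\xi\tilde V(\xi^4)\equiv(1-4r)\disc\tilde f\pmod 8.
\]
The unit $1-4r$ is a square in $W$ if $r$ is even or if $\FF_4\subseteq\FF_q$. Hence $\disc\tilde f$ is a square, and the Frobenius at $P$ is an even permutation, as in \cite{Swan}. By Chebotarev's theorem, $G_f\leq A_n$.
\end{proof}

\section{Cubic and reducible polynomials}

For $n=3$ the exponent in Theorem~\ref{thm:main} equals $n-1$, so a further saving is needed.

\begin{lemma}\label{lem:cubic}
Let $n=3$. The number of $f\in\cF_d$ with $G_f=A_3$ is $O(H^{17/9+\eps})$.
\end{lemma}

\begin{proof}
Let $M=K(\theta)$, let $\sigma$ generate its Galois group, and let $D$ be the pole divisor of $\theta$, so that $\deg D\leq d$. For any divisor $D'$ of degree $\leq2d$, the bundle $\pi_*\cO(D')$ has degree at most $2d-\gamma$.

Suppose that $\gamma\geq16d/9$. The sections $1,\theta,\sigma\theta,\theta\cdot\sigma\theta$ of $\pi_*\cO(D+\sigma D)$ span $M$ over $K$. So they satisfy a nontrivial linear relation whose coefficients lie in $R$ and have degree $\leq2d-\gamma\leq2d/9$. The relation says that $\sigma\theta=\mu(\theta)$ for some $\mu\in\mathrm{PGL}_2(K)$, and there are $O(H^{8/9})$ choices for $\mu$. Since $\mu^3$ fixes the three roots, $\mu$ has order $3$. The roots thus form a fibre of $\PP^1\to\PP^1/\langle\mu\rangle$, and $f$ lies in a pencil determined by $\mu$. A pencil contains at most $H$ elements of $\cF_d$. This case contributes $O(H^{17/9})$.

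Suppose that $\gamma<16d/9$. The conductor $\mathfrak f$ of $M$ has degree $\gamma+3$. By class field theory there are at most $3^{1+\omega(\mathfrak f)}q^{\deg\mathfrak f-\deg\rad\mathfrak f}$ cyclic cubic extensions with conductor $\mathfrak f$, where $\omega(\mathfrak f)$ is the number of places in $\mathfrak f$. The Euler product of $\sum_{\mathfrak f}3^{\omega(\mathfrak f)}q^{-\deg\rad\mathfrak f-\eps\deg\mathfrak f}$ converges. So there are $O(q^{(1+\eps)\gamma})$ fields $M$ with a given $\gamma$, and $O(d^3)$ choices of $D$ for each.

Write $\pi_*\cO(D)=\bigoplus\cO(\lambda_i)$ with $\lambda_1\geq\lambda_2\geq\lambda_3$. We have $\lambda_2\geq0$, since $1,\theta\in L(D)$. The ratio of generators of the first two summands has degree $3$ over $K$. So the symmetric square of $\cO(\lambda_1)\oplus\cO(\lambda_2)$ injects into $\pi_*\cO(2D)$, and $3(\lambda_1+\lambda_2)\leq2d-\gamma$. It follows that $\ell(D)\leq\frac32(\lambda_1+\lambda_2)+3\leq d-\gamma/2+3$. This case therefore contributes
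\[
\ll H^{\eps}\sum_{-3\leq\gamma<16d/9}q^{d+\gamma/2}\ll H^{17/9+\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vdW}]
By Theorem~\ref{thm:main} and Lemma~\ref{lem:cubic}, it remains to count the reducible $f$. Since heights add, the number of factorizations $f=(X-c)h$ with $f\in\cF_d$ is
\[
qH^{n-1}+\sum_{j=1}^d(q-1)q^j\Big(\frac H{q^j}\Big)^{n-1}=\frac{q^{n-1}-1}{q^{n-2}-1}H^{n-1}+O(H).
\]
For $2\leq k\leq n/2$, the number of factorizations into monic factors of degrees $k$ and $n-k$ is
\[
\ll\sum_{j=0}^dq^{kj+(n-k)(d-j)}\ll H^{n-2}+dH^{n/2}.
\]
For $n\geq4$ this bounds the number of reducible $f$ without a root, and also the number of $f$ with more than one root. For $n=3$ every reducible $f$ has a root, and $O(d^2H)$ polynomials have more than one. This proves the formula.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Strong} T.~C.~Anderson, S.~Chow, R.~Dietmann, D.~Hokken, P.~Koymans, R.~J.~Lemke Oliver, W.~Sawin and M.~Shusterman, \emph{The strong form of Van der Waerden's conjecture via twisted Chowla}, arXiv:2608.22297.

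\bibitem{BBCL} N.~Bag, S.~Baier, S.~Chakraborty and S.~B.~Lynch, \emph{The large sieve with polynomial moduli over $\FF_q[t]$: a criterion for Zhao's conjecture}, arXiv:2612.04734.

\bibitem{BBM} L.~Bary-Soroker, O.~Ben-Porath and V.~Matei, \emph{Probabilistic Galois theory: the square discriminant case}, Bull. Lond. Math. Soc. 56 (2024), 2162--2177.

\bibitem{BE} L.~Bary-Soroker and A.~Entin, \emph{Explicit Hilbert's irreducibility theorem in function fields}, in: Abelian varieties and number theory, Contemp. Math. 767, Amer. Math. Soc., 2021.

\bibitem{Bhargava} M.~Bhargava, \emph{Galois groups of random integer polynomials and van der Waerden's conjecture}, Ann. of Math. 201 (2025), 339--377.

\bibitem{BP} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989), 337--357.

\bibitem{BCPZZ} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang and K.~Z.~Zheng, \emph{Algorithmic list decoding of Reed--Solomon codes up to capacity}, arXiv:2609.08005.

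\bibitem{CD} S.~Chow and R.~Dietmann, \emph{Enumerative Galois theory for cubics and quartics}, Adv. Math. 372 (2020), 107282.

\bibitem{Dietmann} R.~Dietmann, \emph{Probabilistic Galois theory}, Bull. Lond. Math. Soc. 45 (2013), 453--462.

\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. 42 (2013), 2305--2328.

\bibitem{Gallagher} P.~X.~Gallagher, \emph{The large sieve and probabilistic Galois theory}, Proc. Sympos. Pure Math. 24, Amer. Math. Soc., 1973, 91--101.

\bibitem{GG} M.~Green and P.~Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, in: The Chern Symposium 1979, Springer, 1980, 41--74.

\bibitem{Mahler} K.~Mahler, \emph{An analogue to Minkowski's geometry of numbers in a field of series}, Ann. of Math. 42 (1941), 488--522.

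\bibitem{Schmidt} W.~M.~Schmidt, \emph{Number fields of given degree and bounded discriminant}, Ast\'erisque 228 (1995), 189--195.

\bibitem{Serre} J.-P.~Serre, \emph{Une ``formule de masse'' pour les extensions totalement ramifi\'ees de degr\'e donn\'e d'un corps local}, C. R. Acad. Sci. Paris 286 (1978), A1031--A1036.

\bibitem{Swan} R.~G.~Swan, \emph{Factorization of polynomials over finite fields}, Pacific J. Math. 12 (1962), 1099--1106.

\bibitem{vdW} B.~L.~van der Waerden, \emph{Die Seltenheit der reduziblen Gleichungen und der Gleichungen mit Affekt}, Monatsh. Math. Phys. 43 (1936), 133--147.

\bibitem{Widmer} M.~Widmer, \emph{On number fields with nontrivial subfields}, Int. J. Number Theory 7 (2011), 695--720.

\end{thebibliography}

\end{document}
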